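\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amssymb}

\title[Branched minimal surfaces]{On branch points of minimal surfaces in quasi-Fuchsian manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RH}{\mathbb{RH}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
A surface of least area among the homotopy equivalences from a closed surface to a quasi-Fuchsian manifold is known to be
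embedded. This article shows that a minimal surface in the same homotopy class need not even be immersed. In genus $g$, every even
number of branch points up to a fixed multiple of $g$ occurs for an open set of quasi-Fuchsian representations, and linear growth is
the most possible. It follows that the energy function of an Anosov representation can fail to be strictly plurisubharmonic
on Teichm\"uller space, and that an embedded incompressible surface in a closed hyperbolic $3$-manifold can be homotopic to a minimal
surface with true branch points. The main step is the construction of a complete branched minimal disc in $\RH^3$ whose
ideal boundary is a Jordan curve. An approximate solution is assembled using bridges at infinity, and is then corrected by solving the
Hitchin equations for a nilpotent Higgs bundle.
\end{abstract}

\maketitle

\section{Introduction.}

Fix a closed oriented surface $\Sigma$ of genus $g\geq 2$ and a quasi-Fuchsian representation $\rho:\pi_1\Sigma\to PSL(2,\C)$.
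A \emph{minimal surface for $\rho$} will mean a complex structure on $\Sigma$ together with a $\rho$-equivariant
conformal harmonic map $f:\tilde\Sigma\to\RH^3$. The zeroes of $df$ are its branch points. These complex structures are the critical
points of the energy function $\caE_\rho$ on the Teichm\"uller space $\caT_g$. There is always a minimal surface of least area
\cite{SchY,SacU}. It has no branch points \cite{Oss,Gul} and it is embedded \cite{FreHS}. But $\rho$ can have many other minimal
surfaces \cite{HuaW}, and to the best of our knowledge it has not been known whether these must be immersed.

The question arises in two ways from the theory of Higgs bundles. First, minimal surfaces in $\RH^3$ correspond to nilpotent Higgs
bundles, and branch points to zeroes of the Higgs field \cite{LofM}. The nilpotent cone has one family of components for each
degree of branching, and one would like to know which of these contain quasi-Fuchsian representations. For $PU(2,1)$ with Toledo
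invariant zero, Biswas, Guin and Kumar \cite{BisGK} have shown that branching occurs only for a null set of representations.

Second, Toledo \cite{Tol} proved that $\caE_\rho$ is plurisubharmonic, and for these targets strictly so wherever the harmonic map has
nowhere vanishing differential. Strictness holds everywhere for Hitchin representations \cite{Sle}, and more generally on the Cayley components
\cite{ColTW}. Collier, Toulisse and Wentworth \cite{ColTW} stratify the universal Higgs bundle moduli space by the nullity of the
Levi form of the energy (see also To\v{s}i\'c \cite{Tos}). They observe that their examples of representations confined to the open stratum are Anosov, and ask for a
dynamical description of the strata that a representation can meet.

The aim of this article is to settle the question of branch points.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for every $g\geq 2$ and every even $d$ with $0\leq d\leq cg$, a non-empty open set of quasi-Fuchsian
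representations of $\pi_1\Sigma$ have a minimal surface with exactly $d$ branch points, all simple. Conversely, the total
branching order of a minimal surface for a quasi-Fuchsian representation is even and less than $g-1$.
\end{thm}

These are true branch points, i.e., they do not come from a reparametrisation of an immersion. The converse statement is an easy consequence of
Uhlenbeck's area estimate \cite{Uhl}, and is included to show that the order of growth is correct. We do not determine the best
constant $c$, nor the least genus in which branching occurs.

\begin{cor}\label{cor:psh}
For each representation in Theorem \ref{thm:main}, $\caE_\rho$ has a critical point at which its Levi form has a kernel of complex
dimension $d$.
\end{cor}

This is not the description asked for in \cite{ColTW}, but it shows that the Anosov property neither confines a representation to the
open stratum nor bounds the nullity independently of the genus.

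\begin{cor}\label{cor:closed}
There is a closed hyperbolic $3$-manifold containing an embedded incompressible surface which is homotopic to a minimal surface
with true branch points.
\end{cor}

Theorem \ref{thm:main} is deduced from a statement about the Poincar\'e disc $\caD$.

\begin{thm}\label{thm:disc}
There is a conformal harmonic map $\caD\to\RH^3$ with exactly two branch points, both simple, which is a quasi-isometric embedding.
In particular its ideal boundary is a Jordan curve. At infinity its second fundamental form tends to zero and its induced metric
tends to the Poincar\'e metric, with all derivatives.
\end{thm}

The closest earlier result is due to Hall \cite{Hal}. Answering a question of Meeks, he used the bridge principle to find a Jordan
curve on the unit sphere in $\R^3$ which bounds a non-embedded minimal disc. His disc is immersed. We also use bridges, in the form due to
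Mart\'in and White \cite{MarW}.

The construction runs as follows. We start with two copies of a branched disc whose boundary crosses itself three times, placed a small distance $\eta$
apart. We cut the narrow ribbon between the two boundaries, and push all the crossings along the ribbon and out through the cut by finger moves.
This takes seven bridges, of width comparable to $\eta$, and it makes the boundary embedded. The resulting surface is
minimal only up to an error of order $\eta^{3/2}$. However, it determines a nilpotent Higgs bundle exactly, and the harmonic metric of this
bundle gives a minimal surface with the same branch points. The correction moves the boundary by much less than $\eta$, so the boundary stays embedded.
The same device lets us copy the disc into any closed hyperbolic surface which has room for it.

\section{Definitions.}

We identify $\RH^3$ with the space of Hermitian metrics of determinant one on $\C^2$. A \emph{nilpotent Higgs bundle} over a
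Riemann surface $X$ is a holomorphic rank two bundle $E$ with trivial determinant, together with a holomorphic
$\Phi\in H^0(\operatorname{End}(E)\otimes K)$ for which $\Phi\not\equiv 0$ and $\Phi^2=0$. All metrics $h$ on $E$ will have determinant one. Each determines a
connection
\[
D_h=\nabla_h+\Phi+\Phi^*,
\]
where $\nabla_h$ is the Chern connection, and $h$ is \emph{harmonic} when the curvature $F(D_h)$ vanishes. In that case $h$, written in a flat frame,
is an equivariant conformal harmonic map $\tilde X\to\RH^3$. Its branch divisor $D$ is the divisor of $\Phi$, and its induced metric
is a universal multiple $\sigma_h$ of $\tr(\Phi\Phi^*)$. We use the notation $\sigma_h$ whether or not $h$ is harmonic.

Let $N$ be the kernel line bundle of $\Phi$. In the smooth orthogonal splitting $E=N\oplus N^{-1}$,
\begin{equation}\label{eq:normal}
\bar\partial_E=\begin{pmatrix}\bar\partial&\beta\\0&\bar\partial\end{pmatrix},\qquad
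\Phi=\begin{pmatrix}0&s\\0&0\end{pmatrix},\qquad N^2\simeq K^{-1}(D),
\end{equation}
where $s$ is the canonical section of $\mathcal{O}(D)$ and $\beta$ is a $(0,1)$-form with values in $K^{-1}(D)$ (cf.\ \cite{LofM}). Up to the choice
of the square root $N$, the triple $(E,\Phi,h)$ is equivalent to the triple $(D,\beta,\sigma_h)$. When $h$ is harmonic $\beta^*$ is a holomorphic section of $K^2(-D)$,
and the $(2,0)$-part $q$ of the second fundamental form is a constant multiple of $s\beta^*$. The totally geodesic plane has
$D=0$, $\beta=0$ and $\sigma_h$ hyperbolic. When $X$ is closed, $(E,\Phi)$ is stable exactly when $\deg D<2g-2$, and it then has
a harmonic metric \cite{Hit87}.

Recall that $\rho$ is quasi-Fuchsian precisely when a $\rho$-equivariant continuous map $\tilde\Sigma\to\RH^3$ is a quasi-isometric embedding.

In half-space coordinates $(x,y,z)$ the height is $z$. Derivatives of functions on a plane in $\RH^3$ are measured in its hyperbolic
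metric. The letters $C,c$ denote positive constants which can change from line to line, and which never depend upon the small parameters
$\epsilon,\eta$.

\section{Correcting an almost minimal surface.}

The metrics $\sigma$ we meet will be complete, and smooth except for isolated zeroes. Each agrees, outside fixed discs about its zeroes,
with a smooth conformal metric $\hat\sigma\geq\sigma$ whose lift to the universal cover has bounded geometry. Forms are measured using
$\hat\sigma$, and the constants in this section may depend upon its geometry bounds.

\begin{lem}\label{lem:correct}
Let $(E,\Phi)$ be a nilpotent Higgs bundle over $X$, assumed stable if $X$ is closed. Let $h$ be a metric for which
$\sigma=\sigma_h$ is as above and $D_h$ is flat on the discs about the zeroes. Let $\psi:X\to(0,1]$ be locally Lipschitz, with
$|d\log\psi|\leq 2$ and $\Delta_\sigma\psi\leq\tfrac45\psi$ weakly. Suppose $|F(D_h)|\leq\epsilon\psi$ with $\epsilon$ sufficiently
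small. Then $E$ has a harmonic metric $h'$, and $(E,D_{h'},h')$ is isomorphic to $(E,D_h+b,h)$ for a trace-free one-form $b$ with
$|b|\leq C\epsilon\psi$.
\end{lem}

\begin{proof}
If $X$ is closed let $h'=hk$ be the harmonic metric. Otherwise, first let $h'=hk$ be the harmonic metric on a compact smooth
subdomain with $k=I$ on the boundary \cite{Don,LiM}. We have
\begin{equation}\label{eq:k}
-F(D_h)=\bar\partial(k^{-1}\partial_hk)+[\Phi,k^{-1}\Phi^*k-\Phi^*].
\end{equation}
Let $e^{\pm\lambda}$, with $\lambda\geq 0$, be the eigenvalues of $k$. Where $\lambda>0$, write $\Phi=(\phi_{ij})$ in a unitary eigenframe and take
the diagonal part of \eqref{eq:k}. The off-diagonal part of $\nabla_h$ contributes a term of the same form and sign as $\Phi$ does
(cf.\ \cite[Lemma 3.1]{Sim}). Discarding it gives
\[
\Delta_\sigma\lambda\geq\frac{|\phi_{12}|^2(e^{2\lambda}-1)+|\phi_{21}|^2(1-e^{-2\lambda})}{|\Phi|^2}-C_0\epsilon\psi .
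\]
The normalisation can be read off from the totally geodesic case, in which $\sigma$ and $e^{2\lambda}\sigma$ are both hyperbolic and
$\Delta_\sigma\lambda=e^{2\lambda}-1$. Since $\Phi$ is nilpotent, $|\Phi|^2=(|\phi_{12}|+|\phi_{21}|)^2$. Therefore
\[
\Delta_\sigma\lambda\geq\tfrac12(1-e^{-2\lambda})-C_0\epsilon\psi.
\]
After multiplication by the area form of $\sigma$ this also holds at the zeroes of $\Phi$.

Set $W=7C_0\epsilon\psi$ and assume $W\leq\tfrac1{20}$. Then $\tfrac12(1-e^{-2W})\geq\tfrac{19}{20}W$, so
\[
\Delta_\sigma W\leq\tfrac45W\leq\tfrac12(1-e^{-2W})-C_0\epsilon\psi.
\]
The maximum principle gives $\lambda\leq W$. Now \eqref{eq:k} says that $\bar\partial(k^{-1}\partial_hk)=O(\epsilon\psi)$, with
$k-I=O(\epsilon\psi)$. The curvature of $\nabla_h$ is bounded and $\psi$ varies by a bounded factor on unit balls, so interior estimates give
$|\nabla_hk|\leq C\epsilon\psi$. When $X$ is not closed these bounds allow us to pass to a limit along an exhaustion. Finally, define $b$ by
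$D_h+b=k^{1/2}D_{h'}k^{-1/2}$.
\end{proof}

\begin{prop}\label{prop:correct}
Let $f:X\to\RH^3$ be a conformal branched immersion of a simply connected surface, with finitely many branch points. Assume that its induced metric
$\sigma$ is as above and that $f$ is minimal on the discs about its branch points. Let $o_1,\ldots,o_m\in X$ have images in a fixed compact set, let
$d_j$ be the $\sigma$-distance from $o_j$, and suppose the mean curvature satisfies
\[
|H|+|dH|\leq\epsilon\psi,\qquad\psi=\frac1m\sum_je^{-3d_j/2}.
\]
If $\epsilon$ is small there is a map $G:X\to SL(2,\C)$ such that $f'(p)=G(p)f(p)$ is conformal and harmonic, with the same
branch divisor as $f$, and
\begin{equation}\label{eq:G}
|G^{-1}dG|_{f}\leq C\epsilon\psi,\qquad |G^{-1}dG|\leq C\epsilon\sum_je^{-d_j/2},\qquad |G-I|\leq C\epsilon.
\end{equation}
The first norm uses the Hermitian metric $f(p)$, and the other two use a fixed metric $o\in\RH^3$.
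\end{prop}

\begin{proof}
Regard $f$ as a metric $h$ on the trivial bundle, and split the trivial connection as $d=\nabla+\Phi+\Phi^*$, with $\nabla$ unitary
and $\Phi$ of type $(1,0)$. Conformality means that $\Phi$ is nilpotent. Up to constants, $\bar\partial^\nabla\Phi$ is the tension field and
$[\Phi^*,\Phi]$ is the unit normal times the area form. So there is a constant multiple $a$ of $H\Phi^*$ for which $\Phi$ is
holomorphic with respect to $\bar\partial^\nabla+a$. This gives a nilpotent Higgs bundle with $D_h=d+a-a^*$, and
$|F(D_h)|\leq C(|H|+|dH|)$.

By the Gauss equation $\sigma$ has curvature at most $-1+H^2$, and its cone angles exceed $2\pi$. Hence $\Delta_\sigma d_j\geq 0.99$ weakly, and
\[
\Delta_\sigma\psi\leq\left(\tfrac94-\tfrac32\cdot0.99\right)\psi\leq\tfrac45\psi.
\]
Lemma \ref{lem:correct} provides a flat connection $d+b$, with $|b|_f\leq C\epsilon\psi$, for which $h$ is conformal and harmonic and has the same branch
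divisor. Solve $dG=Gb$ with $G(o_1)=I$. Then $G$ carries $d+b$ to $d$ and $h$ to $f'$.

We have $|b|\leq e^{\dist(o,f)}|b|_f$, and $\dist(o,f)\leq d_j+C$ for every $j$. This gives the second inequality. Along any geodesic in the
CAT(0) space $(X,\sigma)$ we have $d_j\geq|t-t_j|$ for some $t_j$, so $e^{-d_j/2}$ has integral at most $4$. Integrating along geodesics from $o_1$, with bounded
detours near the branch points, gives the third.
\end{proof}

\section{A branched disc and a family of bridges.}

We use the following facts from \cite{MarW} about surfaces in $\RH^3$ which minimise area modulo two.
\begin{enumerate}
\item[(a)] Where its ideal boundary is a smooth embedded curve, such a surface is smooth up to that boundary and meets the sphere at infinity orthogonally
(\cite{HarL,Ton}, \cite[Thm 3.2]{MarW}).
\item[(b)] A sequence of such surfaces has a subsequence which converges smoothly, with multiplicity one, on compact sets. Near an arc
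to which the ideal boundaries converge smoothly with multiplicity one, the convergence is smooth up to the ideal boundary. An arc to which
they converge smoothly with even multiplicity is disjoint from the closure of the limit \cite[Thm 3.3]{MarW}.
\item[(c)] Let $S$ be uniquely area minimising, smooth up to its ideal boundary, and strictly $L^\infty$ stable. Let $\ell$ be a smooth arc at
infinity which meets $\partial S$ orthogonally and only at its ends. If bridges $Q_n$ shrink nicely to $\ell$, then for large $n$ the curve
$\partial S\,\triangle\,\partial Q_n$ bounds an area minimising surface homeomorphic to $\bar S\cup Q_n$. These surfaces converge smoothly to $\bar S$
away from $\ell$ \cite[Thm 6.2]{MarW}.
\end{enumerate}
Strict $L^\infty$ stability holds whenever there is a positive Jacobi field which tends to infinity at the ideal boundary \cite[Thm 4.4]{MarW}. Our bridges
will be strips of constant half-width $\mu\eta$ about $\ell$, for a fixed $\mu$, with the four corners rounded off at scale $\eta$ by a fixed convex profile.
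These shrink nicely as $\eta\to0$: on rescaling by the width, the new boundary converges smoothly to a pair of parallel lines or to the boundary of a ``skillet'' in the sense of \cite{MarW}.

We also note a consequence of (a). Suppose a minimal graph $y=U(x,z)$ is smooth up to $z=0$ and $U(x,0)=0$. The minimal surface equation and its
$z$-derivative give $U_z=0$ and $U_{zz}=U_{xx}$ along $z=0$. Hence
\begin{equation}\label{eq:cubic}
U=O(z^3).
\end{equation}

Our first piece is a two-valued graph obtained by Schwarz reflection. This is a classical way to force a branch point: see \cite{SimW,FraMM} for
related Euclidean constructions. Use the upper half-space over $\C$ and let $\delta_t$ be dilation by $e^t$. Choose a smooth odd function $\varphi$ with
\[
\varphi(\theta+\tfrac{2\pi}3)=-\varphi(\theta),\qquad\varphi>0\ \text{on}\ (0,\tfrac{2\pi}3),\qquad\sinh\varphi(\theta)=\sin\theta\ \text{near}\ 0,
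\]
and define
\[
\gamma_A(\theta)=e^{\varphi(\theta)+i\theta},\qquad\theta\in\R/4\pi\Z.
\]
Set $\theta_k=2\pi k/3$ for $k\in\Z/6$. Near $\theta_k$ this curve lies on the circle
\begin{equation}\label{eq:Ck}
C_k=\{e^{t+i\theta}:\sinh t=(-1)^k\sin(\theta-\theta_k)\},
\end{equation}
which passes through $\pm e^{i\theta_k}$. Since $\varphi(\theta+2\pi)=-\varphi(\theta)$, the only self-intersections are
$\gamma_A(\theta_k)=\gamma_A(\theta_{k+3})$, and these three crossings are orthogonal.

\begin{lem}\label{lem:A}
The curve $\gamma_A$ bounds a minimal disc $A$ which is smooth up to the ideal boundary and has exactly one branch point, which is simple.
Take half-space coordinates with origin $\gamma_A(\theta_k)$ in which $C_k$ bounds the plane $\{y=0\}$, and put $r=\sqrt{x^2+z^2}$.
Then near the origin the sheet of $A$ at $\theta_k$ is the normal graph over this plane of a function $a$ with $|\nabla^ja|\leq C_j\,rz^2$ for all $j$.
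\end{lem}

\begin{proof}
Let $o$ be the top of the unit hemisphere. Let $F$ be an area minimising surface bounded by the geodesic rays from $o$ to $1$ and
$e^{i\theta_1}$ and by the ideal arc $\gamma_A[0,\theta_1]$. It is obtained by exhaustion as in \cite{And}, and is smooth along the open rays
\cite{HarS}. It lies in the convex hull of its boundary, hence in the convex wedge $0\leq\theta\leq\theta_1$. Its boundary is a
graph, along the orbits of $\delta_t$, over the boundary of the corresponding sector of the hemisphere. Comparing $F$ with the surfaces $\delta_tF$ by the
maximum principle shows that $F$ is a graph $t=v$ over the sector. The convex hull property also gives $|v|\leq C\dist(\cdot,o)$ near $o$.

The half-turn about the first ray is $(t,\theta)\mapsto(-t,-\theta)$, and similarly for the second. Successive half-turns therefore join six copies of $F$ into a minimal graph
over the double cover of the hemisphere punctured at $o$, with ideal boundary $\gamma_A$. Such graphs locally minimise area, so (a) applies at infinity.
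The area within distance $R$ of $o$ is $O(R^2)$, so the end at $o$ is conformally a puncture, and the harmonic parametrisation extends across it. By the bound on $v$
the tangent plane at $o$ is transverse to the orbit of $\delta_t$. The projection to the hemisphere has degree two, so $o$ is a simple branch point.

For the last statement we may put $-e^{i\theta_k}$ at infinity, so that the ray is the $z$-axis. The sheet is then a graph $y=U(x,z)$, and $U$ is odd in $x$
by the half-turn symmetry. With \eqref{eq:cubic} this shows that $U/(xz^3)$ is smooth, which gives the estimate.
\end{proof}

The other pieces come from (c). Let $S$ be the union of two discs. One is a plane, and the other is either a plane or the minimal disc bounded by a smooth convex curve.
The latter is unique and is a radial graph \cite{HarL}, so dilation gives a positive Jacobi field which tends to infinity at the ideal boundary.
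Say that the two boundary curves are \emph{far apart} if they are separated by two disjoint planes whose distance exceeds a suitable absolute
constant. Catenoid barriers then show that the two curves bound no connected minimal surface \cite{CarGT}. So $S$ satisfies the hypotheses of (c).
Given an arc $\ell$ which joins the two curves as in (c), let $S_\eta$ be the area minimising disc for the bridge of half-width $\mu\eta$.

\begin{lem}\label{lem:bridge}
Let $P$ be a component of $S$ which is a plane. Take half-space coordinates in which $P=\{y=0\}$ and $\ell$ ends at the origin, and put
$r=\sqrt{x^2+z^2}$. There is a constant $\Lambda$ such that, for small $\eta$, $S_\eta$ contains the normal graph over $P\cap\{r\geq\Lambda\eta\}$
of a function $u$ with
\[
|\nabla^ju|\leq C_j\left(\frac{\eta z}{r^2}\right)^{3/2}\quad\text{for all } j.
\]
\end{lem}

\begin{proof}
Let $r_n\to0$ and $\eta_n/r_n\to0$. Away from $0$ and $\infty$, the boundaries of $r_n^{-1}S_{\eta_n}$ converge to $\partial P$ with multiplicity one
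and to a ray with multiplicity two. By (b) any limit surface has its ideal boundary in $\partial P$, so it is $P$, and the convergence near the unit semicircle
is smooth up to the ideal boundary. Combine this with the convergence in (c). We find that, for $\Lambda$ large and $\eta$ small, $S_\eta$ contains a graph $u$
over $\{r\geq\Lambda\eta/2\}$ whose $C^2$ norm is as small as we please. Further, $u$ tends to zero at the ideal boundary, and by \eqref{eq:cubic} we have
$|u|\leq C(z/r)^2$ on the semicircle $r=\Lambda\eta/2$.

The minimal surface equation for $u$ can be written as $a^{ij}\nabla_i\nabla_ju=a_0u$, with $a^{ij}$ close to the metric of $P$ and $a_0$ close to $2$. The
function $w=(\eta z/r^2)^{3/2}$ satisfies $\Delta w=\tfrac34w$ and $|\nabla^2w|\leq Cw$, so it is a supersolution. The maximum principle gives
$|u|\leq Cw$, and Schauder estimates bound the derivatives.
\end{proof}

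By (b), the second fundamental form of $S_\eta$ and its derivatives are bounded independently of $\eta$. Also by (b), after a Euclidean dilation by $\eta^{-1}$ the surfaces
$S_\eta$ are uniformly smooth near their ideal boundaries.

\section{A branched disc with embedded boundary.}

Our aim in this section is to prove Theorem \ref{thm:disc}. We begin by placing the pieces.

Set $A_0=A$ and $A_1=\delta_\eta A$. All the crossings of $\partial A_0\cup\partial A_1$ lie within $O(\eta)$ of the three points
$p_0=1$ and $p_\pm=e^{\pm i\theta_1}$. Let $\alpha_\pm=\gamma_A(\pm[0,\theta_1])$. This is an arc from $p_0$ to $p_\pm$ which meets the rest of $\gamma_A$ only at its ends.
By \eqref{eq:Ck}, $\alpha_+$ meets $C_4$ only at $p_+$, and $\alpha_-$ meets $C_2$ only at $p_-$. Both intersections are orthogonal.

Change coordinates on the sphere by an isometry of $\RH^3$, to a coordinate $\zeta=x+iy$ with $p_0$ at the origin and $-1$ at infinity. We can arrange that $C_0$ is the real axis,
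$C_3$ is the imaginary axis, $\alpha_+$ starts along the positive real axis, and the flow $\delta_t$ has velocity $\pm1+i$ at the origin. Widths will be measured using $|d\zeta|$.

Near $p_+$ the curves $\partial A_0$ and $\partial A_1$ contain arcs of $C_4$ and $\delta_\eta C_4$, whose distance apart is comparable to $\eta$. Call these the
\emph{near arc} and the \emph{far arc}, in the order in which $\gamma_A$ meets them coming from $p_0$ along $\alpha_+$. The stabiliser of $C_4$ is transitive on each side of $C_4$. So
there are smooth families of M\"obius maps $m_\eta$ and $m'_\eta$, equal to the identity at $\eta=0$, which take $C_4$ to the circles containing the near and far arcs
respectively, and whose initial velocities at the origin are $3$ and $4$. Choose families for $C_2$ and $p_-$ in the same way, with velocities $-3$ and $-4$.

Now fix $L>0$ so small that the square $[-3L,3L]^2$ has three properties. It meets $\gamma_A$ only in the two axes. It is far apart from $C_2$ and $C_4$. On it, all five
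velocity fields are within $\tfrac1{10}$ of their values at the origin. In the right half of this square choose a smooth convex curve $\Omega$ which is symmetric about the real axis
and contains the segment $[-2iL,2iL]$. The curve $\tfrac12\Omega$ lies inside $\Omega$ and touches it only along the imaginary axis.

Let $B_0,B_1$ be circles with centre $iL/2$ and radii $r_0\ll r_1\ll L$. Choose the radii so that any two of $C_0,B_0,B_1$ are far apart, and so that $B_1$ meets $\pm\tfrac12\Omega$ only on the imaginary axis.
By the implicit function theorem we can change the radius of $B_1$ and the height of its centre by $O(\eta)$ to obtain a circle $B_1^\eta$ whose inversive
distances from $\delta_\eta C_0$ and $B_0$ equal those of $B_1$ from $C_0$ and $B_0$. (Moving the centre changes the first distance, and fixes the second to first order. Changing the radius changes the second.)
So each of the pairs $(\delta_\eta C_0,B_1^\eta)$ and $(B_0,B_1^\eta)$ is the image of the corresponding fixed pair under a M\"obius map within $O(\eta)$ of the identity.

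We now take seven of the discs $S_\eta$. Each is built from a fixed pair of curves and a fixed arc, and is then moved by a M\"obius map within $O(\eta)$ of the identity.
\[
\begin{array}{c|c|c|c|c}
&\text{curves}&\text{arc }\ell&\text{half-width}&\text{moved}\\ \hline
1&C_0,\ B_0&i[0,\tfrac L2-r_0]&M\eta&\text{not at all}\\[2pt]
2&C_0,\ B_1&i[0,\tfrac L2-r_1]&2M\eta&\text{to }\delta_\eta C_0,\ B_1^\eta\\[2pt]
3&B_0,\ B_1&i[\tfrac L2+r_0,\tfrac L2+r_1]&M\eta&\text{to }B_0,\ B_1^\eta\\[2pt]
4&C_4,\ \Omega&\alpha_+\text{ outside }\Omega&2M\eta&\text{by }m_\eta\\[2pt]
5&C_4,\ \tfrac12\Omega&\alpha_+\text{ outside }\tfrac12\Omega&M\eta&\text{by }m'_\eta
\end{array}
\]
Bridges 6 and 7 are defined like 4 and 5, using $C_2$, $\alpha_-$, $-\Omega$ and $-\tfrac12\Omega$. The constant $M$ is chosen so that $M\eta$ is much larger than all the
displacements involved. Each corner is rounded within a distance $c\eta$, which is much smaller than the spacing between $\partial A_0$ and $\partial A_1$.

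Take $\partial A_0$, $\partial A_1$, $B_0$, $B_1^\eta$ and the four moved convex curves. Cut a gap at each end of each bridge, and insert the two edges of the bridge. The seven bridges
join the eight closed curves in the pattern of a tree, so the result is a single closed curve $\Gamma$.

\begin{lem}\label{lem:curve}
For small $\eta$ the curve $\Gamma$ is embedded. Moreover, for some $c>0$, every disc of radius at most $c\eta$ centred on $\Gamma$ meets it in a single arc.
\end{lem}

\begin{proof}
Different strands approach each other only near $\alpha_\pm$ and near the imaginary axis in the square. We list the strands in these places.

Along $\alpha_+$ there is one strand of each $\partial A_j$. Both run inside bridge 5, which runs inside bridge 4 for the whole length of the latter. At $p_+$, bridge 4
ends on the near arc, and bridge 5 passes through the resulting gap to end on the far arc. The two strands pass through both gaps. At the other end, bridge 4 ends on
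$m_\eta\Omega$, and bridge 5 passes through that gap to end on $m'_\eta(\tfrac12\Omega)$. Again the two strands pass through both gaps, and they continue towards the
origin at heights $y=0$ and $y\approx\eta$. The picture along $\alpha_-$ is the same.

Along the imaginary axis there are six vertical strands. Those of $\partial A_0$ and $\partial A_1$ lie at $x=0$ and $x\approx\pm\eta$. The flat sides of the convex curves lie at $x\approx\pm3\eta$ and
$x\approx\pm4\eta$. The errors here are less than $\eta/5$. The convex curves bend away from the imaginary axis, and each smaller one stays inside the larger one on the same side.

Going up the imaginary axis, these six strands have to cross the horizontal strands of $\partial A_0$ and $\partial A_1$, and then $B_1^\eta,B_0,B_0,B_1^\eta$.
They do so through the gaps made by bridges $1,2,2,1,3,3$ respectively, and they run inside all three of these bridges. Bridge 1 runs inside bridge 2 and passes through both of its gaps.

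So no two strands cross. In each case distinct strands are at least $c\eta$ apart, and each has curvature $O(\eta^{-1})$.
\end{proof}

Next we join the surfaces. There are ten ends of bridges which lie on $\partial A_0$, $\partial A_1$, $B_0$ or $B_1^\eta$. At such an end let $V$ be the corresponding surface, i.e., $A_j$ or the plane bounded by
the circle. Use the coordinates of Lemma \ref{lem:bridge}, moved along with the disc $S_\eta$. For a small fixed $r_*$, the relevant sheet of $V$ is the normal
graph over $P\cap\{r\leq2r_*\}$ of a function $a$. Either $a=0$ or, by Lemma \ref{lem:A}, $|\nabla^ja|\leq C_j(r+\eta)z^2$. The term $\eta$ appears because the origin has moved by $O(\eta)$ along the circle.

Let $\chi$ be a cut-off function equal to $1$ on $[0,\tfrac43]$ and to $0$ on $[\tfrac53,\infty)$. Delete the graph of $a$ from $V$, delete the graph of $u$ from $S_\eta$, and
insert the graph of
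\[
\chi(r/r_*)\,u+\bigl(1-\chi(r/\Lambda\eta)\bigr)\,a,\qquad\Lambda\eta\leq r\leq2r_*.
\]
Nothing is done at the convex curves. We obtain a branched immersion $f:X\to\RH^3$ of a disc, which we make conformal by giving $X$ the induced complex structure. It has two simple branch points.
It is smooth up to the ideal boundary, which it meets orthogonally, and its boundary map $\gamma$ parametrises $\Gamma$. Its geometry is bounded independently of $\eta$.

The mean curvature vanishes outside the ten inserted graphs. On each of these we estimate $|H|+|dH|$ using the minimality of the graphs of $u$ and $a$. The cut-off functions have bounded derivatives. Up to a constant, the bounds are
\[
\begin{array}{ll}
\eta z^2&\text{for }r\leq2\Lambda\eta,\ \text{from the size of }a,\\[2pt]
(\eta z/r^2)^{3/2}\,rz^2&\text{for }2\Lambda\eta\leq r\leq r_*,\ \text{from the product of the sizes of }u\text{ and }a,\\[2pt]
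(\eta z)^{3/2}&\text{for }r\geq r_*,\ \text{from the size of }u.
\end{array}
\]
Since $z\leq r$, each is at most $C(\eta z)^{3/2}$. Let $o_j$ be the point of the $j$-th inserted graph over $(x,z)=(0,r_*)$. Moving vertically upwards in the graph shows that
$d_j\leq\log(1/z)+C$ there, because the bounds for $u$ and $a$ are uniformly integrable against $dz/z$. Therefore
\[
|H|+|dH|\leq C\eta^{3/2}\sum_je^{-3d_j/2}.
\]
Proposition \ref{prop:correct} applies with $\epsilon=C\eta^{3/2}$. It gives a minimal surface $f'=Gf$ with two simple branch points.

\begin{lem}\label{lem:inj}
For small $\eta$, $f'$ extends continuously to the closed disc $\bar X$, and its boundary map $\gamma'$ is injective.
\end{lem}

\begin{proof}
Work in the ball model centred at $o$, and now let $z$ be the Euclidean distance from $f(p)$ to the sphere. Since $d_j\geq\log(1/z)-C$, the second
inequality in \eqref{eq:G} bounds the Euclidean gradient of $G$ by $Cz^{-1/2}$. So $G$ extends continuously to $\bar X$, and $\gamma'(\xi)=G(\xi)\gamma(\xi)$.

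Take distinct $\xi_1,\xi_2\in\partial X$ and set $\tau=|\gamma(\xi_1)-\gamma(\xi_2)|>0$. Fix a small $c>0$. If $\tau\geq c\eta$ then $\gamma'(\xi_1)\neq\gamma'(\xi_2)$, because
$|\gamma'-\gamma|\leq C\eta^{3/2}$.

Suppose $\tau<c\eta$. By Lemma \ref{lem:curve} the two points lie on one short arc of $\partial X$. Near this arc, uniformly in $\eta$, $f$ parametrises a graph of bounded
slope over a Euclidean half-disc of radius comparable to $\eta$, orthogonal to the sphere. So there is a point $p\in X$, with $z$ comparable to $\tau$, which is joined to each $\xi_i$ by a path
of Euclidean length at most $C\tau$ along which $|f-\gamma(\xi_i)|\leq Cz$.

An element of $\mathfrak{sl}(2,\C)$ with unit norm at a point of height $z$ moves the ideal points within distance $Cz$ of that point at Euclidean speed $O(z)$. So the first inequality in
\eqref{eq:G} shows that, along the path to $\xi_i$, the point $G\gamma(\xi_i)$ moves by $O(\epsilon)$ per unit of Euclidean length. Thus
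\[
|\gamma'(\xi_i)-G(p)\gamma(\xi_i)|\leq C\epsilon\tau.
\]
Since $G(p)=I+O(\epsilon)$, we get $|\gamma'(\xi_1)-\gamma'(\xi_2)|\geq(1-C\epsilon)\tau>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Fix such an $\eta$. Since $\bar X$ is a smooth bordered Riemann surface we can identify it with $\bar\caD$. As $f$ meets the sphere orthogonally, it is asymptotically totally
geodesic and its induced metric is asymptotic to the Poincar\'e metric. By \eqref{eq:G}, the distance between $G(p)^{-1}f'$ and $f$ on the unit ball about $p$ tends to zero as $p\to\partial\caD$.
Since $f'$ is harmonic, elliptic estimates give the stated behaviour at infinity.

In particular, outside some compact disc $\caD_0$, geodesics of $\caD$ are mapped to curves with speed between $\tfrac12$ and $2$ and curvature at most $\tfrac12$. Such curves are uniform
quasi-geodesics. A geodesic which meets $\caD_0$ consists of a bounded segment and two rays outside $\caD_0$. The pairs of end points of these geodesics form a compact set of distinct pairs, so by
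Lemma \ref{lem:inj} their images are uniformly separated. Hence these geodesics are also mapped to uniform quasi-geodesics.
\end{proof}

\section{Closed surfaces.}

We prove Theorem \ref{thm:main} in two steps. The first gives a single representation and the second shows that it can be varied.

\begin{lem}\label{lem:close}
There is an $R>0$ with the following property. If a closed hyperbolic surface $Y$ contains $n$ disjoint embedded discs of radius $R$, then $Y$ carries a minimal surface with exactly $2n$
branch points, all simple, for some quasi-Fuchsian representation.
\end{lem}

\begin{proof}
Let $(D,\beta,e^{2w}\sigma_0)$ be the data \eqref{eq:normal} of the map $f'$ of Theorem \ref{thm:disc}, where $\sigma_0$ is the Poincar\'e metric. Both $\beta$ and $w$ tend to zero at infinity, with all
derivatives. Cut them off between the radii $R-1$ and $R$. Use these data on each of the $n$ discs in $Y$, and use $\beta=0$ and the hyperbolic metric elsewhere.

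The divisor has even degree $2n$, so the square root $N$ exists. For large $R$, comparing areas gives $2n<2g-2$. We therefore have a stable nilpotent Higgs bundle on $Y$ with a metric $h$. The curvature $F(D_h)$
is supported in the annuli and tends uniformly to zero as $R\to\infty$. Lemma \ref{lem:correct}, with $\psi=1$, gives a flat connection $D_h+b$ for which $\sup|b|\to0$ as $R\to\infty$,
independently of $Y$ and $n$. Let $f_Y:\tilde Y\to\RH^3$ be the resulting minimal surface.

Fix $T>0$ and consider a geodesic segment of length $T$ in $\tilde Y$. Either it lies in a lift of one of the discs of radius $R-1$, or it misses all lifts of the concentric discs of radius $R-1-T$.
In the first case the data along it are those of $f'$. In the second case they tend to those of the totally geodesic plane as $R\to\infty$. So for large $R$, by continuity of parallel transport, $f_Y$ is within
distance $1$ on this segment of an isometric image of $f'$ or of a plane. The restriction of $f_Y$ to the segment is thus a quasi-geodesic, with constants independent of $T$.

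Choose $T$ large enough for the local-to-global principle for quasi-geodesics in $\RH^3$ to apply, and then choose $R$. Then $f_Y$ is a quasi-isometric embedding, so its holonomy is quasi-Fuchsian.
\end{proof}

For even $d$ with $0\leq d\leq2g-4$, let $\caV_d$ be the space of triples consisting of a point $X\in\caT_g$, a reduced divisor $D$ of degree $d$ on $X$, and a class $[\beta]\in H^1(K^{-1}(D))$. This is a connected complex
manifold of dimension
\[
(3g-3)+d+(3g-3-d)=6g-6,
\]
which is the dimension of the $PSL(2,\C)$ character variety. By \eqref{eq:normal} each triple determines a representation, and this holonomy map is real analytic \cite{ColTW}. The next lemma says that simple
branch points in three dimensions generically persist under perturbation. For Plateau's problem this phenomenon goes back to B\"ohme and Tromba \cite{BohT}.

\begin{lem}\label{lem:open}
The holonomy map is a local diffeomorphism on a dense open subset of $\caV_d$.
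\end{lem}

\begin{proof}
By analyticity it is enough to find one point at which its differential is injective. The bundle $K^2(-D)$ has degree at least $2g$, so it has a section which does not vanish on $D$. Let $\beta_0$ be the
adjoint of this section for the harmonic metric at $[\beta]=0$, and take the class $t[\beta_0]$ for small $t>0$. For the harmonic metric of this class, $\beta/t\to\beta_0$ as $t\to0$. So $q$ has simple zeroes at the points of $D$.
Also, the second variation of area
\[
\int|dv|^2+(2-|I\!I|^2)v^2\,dA
\]
is positive definite, since $|I\!I|^2dA$ is a constant multiple of $|\beta|^2$.

Take a tangent vector in the kernel, and represent it by a family of minimal surfaces $f_t$ with complex structures $J_t$. We may assume that $D$ is fixed, that $J_t$ is constant near $D$, and that the
holonomy is constant to first order. The normal part of $\dot f$ is then a smooth Jacobi field on $\Sigma$, so it vanishes. Thus $\dot f=df(Z)$ for a vector field $Z$ on $\Sigma\setminus D$, and
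$\dot J$ and $\dot q$ are the Lie derivatives of $J$ and $q$ along $Z$.

In a local coordinate $\zeta$ centred at a point of $D$, the field $Z$ is holomorphic with at most a simple pole. Write $Z=(Z_{-1}\zeta^{-1}+Z_0+\ldots)\partial_\zeta$ and $q=(q_1\zeta+\ldots)d\zeta^2$, with $q_1\neq0$. Every $q_t$
vanishes at $\zeta=0$, and hence so does $\dot q=(Zq'+2Z'q)d\zeta^2$. The polar coefficient is $-Z_{-1}q_1$, so $Z_{-1}=0$. The constant term is then $Z_0q_1$, so $Z_0=0$.
Therefore $Z$ is smooth and vanishes on $D$. To first order the family is a reparametrisation, and the tangent vector is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with the converse. Let $f$ be a minimal surface with total branching order $d$ for a quasi-Fuchsian representation $\rho$. Since $\rho$ lifts to $SL(2,\C)$, \eqref{eq:normal} shows that $d$ is even. If the principal
curvatures are $\pm\kappa$, the Gauss--Bonnet theorem gives
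\[
\operatorname{Area}(f)+\int\kappa^2\,dA=2\pi(2g-2-d).
\]
The least area surface is immersed and stable. Testing its second variation on the constant function gives $\int\kappa^2dA\leq\operatorname{Area}$, so its area is at least $2\pi(g-1)$ \cite{Uhl}. The area of $f$ is no smaller, so
$d\leq g-1$. Equality would make $f$ totally geodesic. But then $f$ would descend to a holomorphic or anti-holomorphic homotopy equivalence between closed surfaces, which is unbranched.

For existence, take $R$ from Lemma \ref{lem:close} and a closed hyperbolic surface of injectivity radius greater than $R$. Cut it along a non-separating simple closed geodesic and join enough copies end to end. This gives a
surface with two geodesic boundary components of equal length which contains an embedded disc of radius $R$. Join $n$ copies of this, and close up with a two-holed hyperbolic surface of any positive genus. Thus, for some $c>0$,
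every genus $g$ with $2n\leq cg$ has a hyperbolic metric containing $n$ disjoint discs of radius $R$.

By Lemma \ref{lem:close}, the open subset of $\caV_{2n}$ with quasi-Fuchsian holonomy is not empty. By Lemma \ref{lem:open} its image contains an open set of representations.
\end{proof}

If one of the branch points were false, the map $\Sigma\to\RH^3/\rho$ would factor through a branched covering onto a surface of smaller genus \cite{GulOR}. This is impossible for a homotopy equivalence.

\begin{proof}[Proof of Corollary \ref{cor:psh}]
By \cite{ColTW}, the nullity of the Levi form at $X\in\caT_g$ equals the corank, at $(E,\Phi)$, of the map $\tr(\Phi^2)$ from the moduli space of Higgs bundles on $X$ to $H^0(K^2)$. We compute this corank by the method of Hitchin
\cite{Hit19} and McIntosh \cite[\S3]{McI}. The tangent space to the moduli space maps onto the sections of the cokernel sheaf of $\ad\Phi$, and the differential is induced by $2\tr(\Phi\,\cdot)$.
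This sheaf has rank one, and $\tr(\Phi\,\cdot)$ maps it onto $K^2(-D)$ with torsion kernel. So the image of the differential is $H^0(K^2(-D))$. This has codimension $d$, since $d<2g-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
By Brooks \cite{Bro}, the quasi-Fuchsian groups contained in cocompact lattices are dense. So one of them has a minimal surface with true branch points. After passing to subgroups of finite index, and to the corresponding
cover of the surface, we may assume that the lattice is torsion free. Quasi-Fuchsian subgroups of such a lattice are separable \cite{Ago}. Hence a compact core of the quasi-Fuchsian manifold embeds in a finite cover of the closed manifold.
In that cover the branched minimal surface is homotopic to an embedded incompressible surface.
\end{proof}

\end{document}
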